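\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The classification of smooth Calogero-Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite subgroups $G\subset Sp(V)$ whose generalised Calogero-Moser space $X_{\bc}$ is smooth for some parameter $\bc$. The question was open for 45 groups in dimension four, and we show that none of them occurs. The obstruction comes from the algebraic index theorem, which expresses the Chern classes of a smooth four-dimensional $X_{\bc}$ through factorisations of elements of $G$ into two reflections. For example, an irreducible group with $N$ reflections must have order dividing $6(N+2)^2$. We also show that if $V/G$ has a symplectic resolution then it has a projective one. Together these results complete the classification of the linear quotients $V/G$ that admit a symplectic resolution, projective or not.
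\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a complex symplectic vector space and $G\subset Sp(V)$ a finite group. The centres of the symplectic reflection algebras $H_{0,\bc}(G)$ of Etingof and Ginzburg \cite{EG} give a family of deformations $X_{\bc}$ of $V/G$, the generalised Calogero-Moser spaces. For an irreducible complex reflection group acting on $\h\oplus\h^*$, Bellamy \cite{Be}, building on \cite{EG} and on work of Gordon \cite{Go}, proved that some $X_{\bc}$ is smooth precisely for $G(m,1,n)$ and $G_4$. The other groups in Cohen's classification of symplectic reflection groups \cite{Co} were studied by Bellamy and Schedler \cite{BS1,BS2}, Yamagishi \cite{Ya}, and Bellamy, Schmitt and Thiel \cite{BST1,BST2}. This work produced one new example, of order $32$, and left 45 groups undecided, all with $\dim V=4$ \cite[Section 6]{BST2}. We decide these cases, confirming the expectation stated in \cite{BST1}.

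\begin{thm}\label{thm:intro}
The variety $X_{\bc}$ is smooth for some $\bc$ if and only if $(V,G)$ is a product of pairs from the following list:
\begin{enumerate}
\item $\Gamma\wr\mathfrak{S}_n$ acting on $(\C^2)^n$, where $n\ge1$ and $\Gamma\subset SL_2(\C)$ is finite;
\item $\mathfrak{S}_{n+1}$ acting on $\h\oplus\h^*$, where $\h$ is its $n$-dimensional reflection representation;
\item $G_4$ acting on $\h\oplus\h^*=\C^4$;
\item $Q_8\times_{\Z/2}D_8\subset SL_2(\C)\otimes O_2(\C)$, of order $32$, acting on $\C^2\otimes\C^2$.
\end{enumerate}
\end{thm}

By theorems of Ginzburg and Kaledin \cite{GK} and Namikawa \cite{Na1}, this also classifies the quotients with a \emph{projective} symplectic resolution. For us a symplectic resolution is any proper birational morphism from a smooth algebraic variety to which the symplectic form extends as a symplectic form. Non-projective ones do occur for quiver varieties \cite{KS}. We show that allowing them does not enlarge the list.

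\begin{thm}\label{thm:proper}
If $V/G$ has a symplectic resolution, then it has a projective symplectic resolution.
\end{thm}

\begin{cor}\label{cor:intro}
The variety $V/G$ has a symplectic resolution if and only if $(V,G)$ is a product of pairs from the list in Theorem \ref{thm:intro}.
\end{cor}

The arguments of \cite{Go,Be,BST1} look for a simple $H_{0,\bc}$-module of dimension less than $|G|$. We assume instead that $X_{\bc}$ is smooth of dimension four, and compute its Chern classes as class functions on $G$ (Theorem \ref{thm:chern}). Their integrality gives three elementary conditions on $G$ (Corollary \ref{cor:num}). The computation combines the algebraic index theorem with trace identities of the kind used in \cite[Section 16]{EG}, \cite[Section 4]{Be} and \cite{BS1}. In Section \ref{sec:main} we apply these conditions to all groups in dimension four, using neither Cohen's tables nor a computer. For $\dim V\ge6$, and for the existence statements, we rely on the papers cited above. Theorem \ref{thm:proper} is proved in Section \ref{sec:proper}, independently of the classification.

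\section{The symplectic reflection algebra at $t=0$}

\subsection{Definitions and notation}
Let $\omega$ be the symplectic form on $V$. A \emph{reflection} is an element $s\in G$ such that $1-s$ has rank two, and $V^s$ is its \emph{mirror}. Write $\cS$ for the set of reflections, $N=|\cS|$, and $A$ for the number of mirrors. Let $\pi_s$ be the projection onto $\mathrm{Im}(1-s)$ along $V^s$, and put $\omega_s(x,y)=\omega(\pi_sx,\pi_sy)$. For a conjugation invariant function $\bc$ on $\cS$, the algebra $H_{t,\bc}$ is the quotient of $TV\rtimes G$ by the relations
\begin{equation}\label{eq:rel}
[x,y]=t\,\omega(x,y)+\sum_{s\in\cS}\bc(s)\,\omega_s(x,y)\,s,\qquad x,y\in V.
\end{equation}
Let $e=|G|^{-1}\sum_g g$. The algebra $eH_{0,\bc}e$ is isomorphic to the centre of $H_{0,\bc}$, and $X_{\bc}$ is its spectrum. We call $G$ \emph{irreducible} if $V$ has no proper non-zero invariant symplectic subspace. Cohomology has complex coefficients.

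\subsection{Results from the literature}

\begin{thm}[\cite{EG}, {\cite[Theorem 7.8]{BG}}]\label{thm:EG}
The algebras $H_{t,\bc}$ form a flat family, with $\operatorname{gr}H_{t,\bc}=SV\rtimes G$. If $X_{\bc}$ is smooth, then $H_{0,\bc}eH_{0,\bc}=H_{0,\bc}$, and the Poisson bracket on $X_{\bc}$ defined by the deformation in $t$ is symplectic.
\end{thm}

A \emph{terminalisation} of a variety is a projective crepant birational morphism to it from a $\Q$-factorial terminal variety.

\begin{thm}[{\cite[Corollary 1.21]{GK}}, {\cite[Section 5]{Na1}}, \cite{Ve}]\label{thm:Nam}
The following are equivalent: some $X_{\bc}$ is smooth; $V/G$ has a smoothing by a Poisson deformation; $V/G$ has a projective symplectic resolution; every terminalisation of $V/G$ is smooth. If they hold, then $G$ is generated by reflections.
\end{thm}

\begin{thm}[\cite{EG,Go,Be,BS1,BS2,BST1,BST2}]\label{thm:known}
The pairs listed in Theorem \ref{thm:intro} satisfy the conditions of Theorem \ref{thm:Nam}. If $G$ is irreducible, satisfies these conditions and has $\dim V\ge6$, then it is of type (1) or (2).
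\end{thm}

Put $k=\C((\hbar))$. The next statement is the four-dimensional case of the algebraic index theorem for holomorphic symplectic manifolds, due to Bressler, Nest and Tsygan.

\begin{thm}[\cite{BNT}; see also \cite{NT}]\label{thm:index}
Let $X$ be a smooth affine symplectic fourfold and $\mathcal{A}$ a deformation quantisation of $\cO(X)$ over $\C[[\hbar]]$. There are a class $\theta\in H^2(X)\otimes k$ and a $\C[[\hbar]]$-linear map $\tau:\mathcal{A}\to H^4(X)\otimes k$, vanishing on commutators, with the following property. If $p$ is an idempotent matrix over $\mathcal{A}$ and $P$ is the vector bundle defined by $p$ modulo $\hbar$, then
\[
\tau(\tr p)=\big[\ch(P)\,\hat A\,\exp\theta\big]_4,\qquad \hat A=1+c_2(X)/24 .
\]
Here $[\ ]_4$ denotes the component in $H^4$.
\end{thm}

The holomorphic theorem applies because, by the Hochschild-Kostant-Rosenberg theorem, $\mathcal{A}$ is isomorphic to a star product given by bidifferential operators, and this extends to holomorphic functions. The class $\hat A$ is $\prod_i (x_i/2)/\sinh(x_i/2)$, where $\pm x_1,\pm x_2$ are the Chern roots of $T_X$.

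\subsection{A product on class functions}
From here to the end of Section \ref{subsec:prim}, we assume that $\dim V=4$ and that $G$ is irreducible and generated by reflections. In particular $A\ge2$.

An element of $G$ is the identity, a reflection, or \emph{elliptic}, meaning that it has no eigenvalue $1$. The space of class functions decomposes accordingly as $\cC=\cC_0\oplus\cC_1\oplus\cC_2$, and we write $f=f_0+f_1+f_2$. The trivial character is $\one$. Let $\delta(g)$ be the positive square root of the determinant of $1-g$ on $\mathrm{Im}(1-g)$. For $s,s'\in\cS$ define $\kappa(s,s')$ by
\[
\omega_s\wedge\omega_{s'}=\kappa(s,s')\,\omega^2/2 .
\]
Thus $\kappa$ is symmetric, and $\kappa(s,s')=\omega_{s'}(x,y)$ for any $x,y\in V^s$ with $\omega(x,y)=1$.

\begin{lem}\label{lem:kappa}
If $V^s=V^{s'}$ then $\kappa(s,s')=0$ and $ss'$ is not elliptic. Otherwise $ss'$ is elliptic and
\[
\kappa(s,s')=\frac{\delta(ss')}{\delta(s)\delta(s')}.
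\]
\end{lem}

\begin{proof}
As $G$ is finite, it preserves a Hermitian norm and an antilinear map $J$ with $J^2=-1$ and $\omega(x,Jx)=\|x\|^2$. A unit vector $x\in V^s$ gives a basis $x,Jx$ of $V^s$. Hence $\kappa(s,s')=\|\pi_{s'}x\|^2\ge0$, with equality exactly when the mirrors agree.

Put $I=\mathrm{Im}(1-s)\oplus\mathrm{Im}(1-s')$. The map $s^{-1}-s'$ is the composite of $(\pi_s,\pi_{s'}):V\to I$, the automorphism $(s^{-1}-1)\oplus(1-s')$ of $I$, and the sum map $I\to V$. With respect to the symplectic volume forms, the first map has determinant $\kappa(s,s')$. So does the last, which is its adjoint. Therefore $\det(1-ss')=\delta(s)^2\delta(s')^2\kappa(s,s')^2$.
\end{proof}

For $f,f'\in\cC_1$ define $f*f'\in\cC_2$, and a particular function $\nu\in\cC_2$, by
\[
(f*f')(g)=\sum_{ss'=g}\kappa(s,s')f(s)f'(s'),\qquad \nu(g)=(\one_1*\one_1)(g)=\sum_{ss'=g}\kappa(s,s').
\]
By Lemma \ref{lem:kappa}, $*$ is a rescaling of the product in the graded ring $\operatorname{gr}Z(\C G)$ of \cite{EG,GK}. In particular it is commutative.

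The invariant $2$-forms on $V$ are multiples of $\omega$ \cite[Lemma 2.23]{EG}, and $\omega_s\wedge\omega=\omega^2/2$. Hence $\sum_s f(s)\omega_s=\frac12\big(\sum_s f(s)\big)\omega$, which gives
\begin{equation}\label{eq:sum}
\sum_{g\in G}(f*f')(g)=\frac12\Big(\sum_{s}f(s)\Big)\Big(\sum_{s}f'(s)\Big).
\end{equation}

\begin{lem}\label{lem:nondeg}
If $b\in\cC_1$ and $b*f=0$ for all $f\in\cC_1$, then $b=0$.
\end{lem}

\begin{proof}
Let $F\subset Z(\C G)$ be the space of central elements supported on $\{1\}\cup\cS$. Then $R=\{z\in Z(\C G): zF\subset F\}$ is a unital subalgebra contained in $F$. By Lemma \ref{lem:kappa} it contains $\sum_s b(s)\delta(s)^{-1}s$, so it is enough to prove that $R=\C$.

Let $z=\sum_g z_gg\in R$. For a mirror $L$ put $\Sigma_L=\sum_{V^s=L}z_s$, and let $\Sigma=\sum_L\Sigma_L$. Let $C$ be the conjugacy class of a reflection with mirror $L$. The coefficients of the elliptic elements in $z\sum_{s\in C}s$ add up to $|C|(\Sigma-\Sigma_L)$. Hence $\Sigma_L=\Sigma$ for every $L$. Summing over $L$ gives $\Sigma=A\Sigma$, so $\Sigma=0$. Thus $z$ acts on the trivial representation by the scalar $z_1$.

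If $z$ is idempotent, this scalar is $0$ or $1$, while $z_1=\dim(\C Gz)/|G|$. So $z$ is $0$ or $1$. Since $R$ is spanned by its idempotents, $R=\C$.
\end{proof}

\section{Chern classes of smooth Calogero-Moser fourfolds}

\subsection{The formula}
Suppose that $X=X_{\bc}$ is smooth, and write $H=H_{0,\bc}$. A representation $\rho$ of $G$, which we identify with its character, defines a vector bundle $P_\rho=eH\otimes_{\C G}\rho$ on $X$. Its rank is $\dim\rho$, since the fibres of $eH$ are regular representations \cite[Theorem 1.7]{EG}, and $P_{\one}=\cO_X$. Extend $\rho\mapsto\ch(P_\rho)$ to a linear map
\[
v=v_0+v_1+v_2:\ \cC\longrightarrow H^0(X)\oplus H^2(X)\oplus H^4(X).
\]
There is no cohomology above degree four, because $X$ is affine.

\begin{thm}\label{thm:chern}
The map $v$ is an isomorphism, and $\ch K_0(X)$ is the image under $v$ of the lattice of virtual characters. It induces isomorphisms $v_1:\cC_1\to H^2(X)$ and $v:\cC_2\to H^4(X)$. Under these identifications the cup product $H^2\times H^2\to H^4$ is $*$, and
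\begin{gather}
c_2(X)=24\cdot\one_2-12\,\nu,\label{eq:c2}\\
c_1(P_\rho)=\rho_1-\rho(1)\one_1,\qquad \ch_2(P_\rho)=\rho_2-\rho(1)\one_2-\one_1*c_1(P_\rho).\label{eq:ch}
\end{gather}
\end{thm}

\begin{proof}
We divide the proof into four claims.

\smallskip\noindent\textbf{Claim 1.} \emph{The first sentence of the theorem holds.}

The algebra $H$ is filtered, with degree zero part $\C G$. Its associated graded algebra $SV\rtimes G$ is noetherian of finite global dimension and has no Hochschild homology above degree four. Under these conditions the inclusion $\C G\subset H$ induces an isomorphism on $K_0$ by Quillen's theorem \cite[\S6, Theorem 7]{Qu}, and on periodic cyclic homology by Block's theorem \cite{Bl}. The Morita equivalence $M\mapsto eM$ identifies $K_0(H)$ with $K_0(X)$, and $HP_0(H)$ with $H^{\mathrm{even}}(X)$. All these maps commute with the Chern character, and $K_0(\C G)\otimes\C\to HP_0(\C G)$ is an isomorphism. This proves the claim.

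\smallskip\noindent\textbf{Claim 2.} $v(\cC_2)\subset H^4(X)$.

We have $v_0(f)=f(1)$, so we need only consider $v_1$. The Koszul bimodule resolution of $SV\rtimes G$ lifts to a resolution of $H$ with terms $H\otimes_{\C G}(\Lambda^iV\otimes\C G)\otimes_{\C G}H$. Multiply it by $e$ on both sides, and put $D(g)=\det(1-g)$. We obtain
\[
[\cO_{\Delta}]=\sum_{\rho\in\mathrm{Irr}\,G}[P_{D\rho}]\boxtimes[P_\rho^\vee]\quad\text{in }K_0(X\times X),
\]
where $\Delta$ is the diagonal. As $\Delta$ has complex codimension four, $\ch(\cO_\Delta)$ has no component in $H^2\otimes H^2$. Hence $\sum_\rho v_1(D\rho)\otimes v_1(\rho)=0$.

For $\ell\in H_2(X,\Q)$ put $\phi=\sum_\rho \ell(v_1(\rho))\rho$. Then $\ell(v_1(f))=\langle f,\phi\rangle$, where $\langle\ ,\ \rangle$ is the usual Hermitian product on $\cC$. Applying $\ell\otimes\ell$ to the last relation gives $\langle D\phi,\phi\rangle=0$. Now $D$ is positive on elliptic elements and zero elsewhere, so $\phi_2=0$. Therefore $v_1(\cC_2)=0$.

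\smallskip\noindent\textbf{Claim 3.} \emph{Define $a_0\in\cC_1\otimes k$ by $a_0(s)=-\bc(s^{-1})/\hbar$. For every $a\in a_0+\cC_1$ there is a class $\theta_a\in H^2(X)\otimes k$ such that}
\begin{equation}\label{eq:star}
\big[v(f)\,\hat A\,\exp\theta_a\big]_4=v\big(f_2+a*f_1+\tfrac12f(1)\,a*a\big)\qquad\text{\emph{for all }}f\in\cC .
\end{equation}

Put $\gamma(s)=-\hbar a(s^{-1})$, so that $\gamma\equiv\bc$ modulo $\hbar$. Let $\mathcal{H}$ be the $\hbar$-adic completion of the $\C[\hbar]$-algebra $H_{\hbar,\gamma}$. Then $\mathcal{A}=e\mathcal{H}e$ is a quantisation of $\cO(X)$. Its Poisson bracket is the one in Theorem \ref{thm:EG}, because $eH_{0,\bc'}e$ is commutative for every $\bc'$. Let $\tau$ and $\theta_a$ be given by Theorem \ref{thm:index}.

By completeness $\mathcal{H}e\mathcal{H}=\mathcal{H}$, so $\tau$ induces a trace $\Tr$ on the Morita equivalent algebra $\mathcal{H}$. Set
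\[
T(f)=\frac1{|G|}\sum_g f(g^{-1})\Tr(g),
\]
and extend $T$ linearly over $k$. If $\rho$ is irreducible, then $T(\rho)=\Tr(p)$ for an idempotent $p\in\C G$ with $\C Gp\cong\rho$. The projective $\mathcal{A}$-module $e\mathcal{H}p$ reduces to $P_\rho$ modulo $\hbar$. Hence $T(f)$ is the left side of \eqref{eq:star}. In particular, Claim 2 shows that $T=v$ on $\cC_2$.

If $x,y\in V^g$ then $g[x,y]=[x,gy]$ has trace zero. Apply this first with $g=s$ and a symplectic basis of $V^s$. Then apply it with $g=1$, summing over the two pairs of a symplectic basis of $V$. Relation \eqref{eq:rel} gives
\[
\hbar\Tr(s)+\sum_{s'}\gamma(s')\kappa(s,s')\Tr(ss')=0,\qquad 2\hbar\Tr(1)+\sum_s\gamma(s)\Tr(s)=0 .
\]
The first equation says that $T(f_1)=T(a*f_1)$. The second says that $T(\one_0)=\frac12T(a)$, and this equals $\frac12T(a*a)$ by the first. Claim 3 follows.

\smallskip
Taking $f$ with $v(f)\in H^4(X)$ in \eqref{eq:star}, we see that $v(\cC_2)=H^4(X)$. By Claim 1, $v_1:\cC_1\to H^2(X)$ is then an isomorphism. We make these identifications from now on, and write the cup product with a dot.

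\smallskip\noindent\textbf{Claim 4.} \emph{The cup product is $*$, we have $\theta_a=a+\one_1$, and \eqref{eq:c2} holds.}

For $f\in\cC_1$, equation \eqref{eq:star} reads $v_2(f)+f\cdot\theta_a=f*a$. Hence
\[
f\cdot(\theta_{a_0+b}-\theta_{a_0})=f*b\qquad\text{for all }f,b\in\cC_1 .
\]
Take the coefficient of $\hbar^0$, with $b$ running through a basis. This produces a linear endomorphism $M$ of $\cC_1$ with $f\cdot Mb=f*b$. By Lemma \ref{lem:nondeg}, $M$ is invertible and the cup product is non-degenerate, in the sense that only zero annihilates $H^2(X)$. It follows that $\theta_{a_0+b}-\theta_{a_0}=Mb$. Writing $\alpha=a+\one_1$, we therefore have $\theta_a=M\alpha+m$ for some $m\in\cC_1\otimes k$ independent of $a$.

Now take $f=\one$ in \eqref{eq:star}. Since $v(\one)=1$, we get
\[
\tfrac1{24}c_2(X)+\tfrac12(M\alpha+m)^2=\one_2-\tfrac12\nu+\tfrac12\,\alpha*\alpha .
\]
The admissible $\alpha$ are Zariski dense in $\cC_1\otimes k$, so this is an identity of polynomials in $\alpha$. Its linear terms give $m=0$, and then its constant terms give \eqref{eq:c2}. Its quadratic terms give $M\alpha\cdot M\alpha'=\alpha*\alpha'=\alpha\cdot M\alpha'$, so $M$ is the identity. This proves Claim 4.

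\smallskip
Finally, $c_1(P_\rho)=v_1(\rho-\rho(1)\one)=\rho_1-\rho(1)\one_1$. Both sides of \eqref{eq:star} are now polynomial in $a$, so we may put $a=-\one_1$ and $\theta_a=0$. Together with \eqref{eq:c2}, this gives the formula for $\ch_2(P_\rho)$.
\end{proof}

\subsection{Numerical consequences}

\begin{cor}\label{cor:num}
If $X_{\bc}$ is smooth, then:
\begin{enumerate}
\item[(i)] $|G|$ divides $6(N+2)^2$;
\item[(ii)] $|G|$ divides $2(N+A)^2$;
\item[(iii)] $\nu(g)=2$ for every elliptic element $g\notin[G,G]$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:chern}, if a class in $K_0(X)$ has its Chern character in $H^4(X)=\cC_2$, then that Chern character is a virtual character of $G$.

(i) Since $X$ is symplectic, $\ch(4-[T_X])=c_2(X)$. By \eqref{eq:c2} and \eqref{eq:sum}, the multiplicity of $\one$ in this virtual character is
\[
\frac{24(|G|-1-N)-6N^2}{|G|}=24-\frac{6(N+2)^2}{|G|}.
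\]

(ii) The class $(4-[P_V])^2$ has Chern character $f*f$, where $f(s)=4-\tr_V(s)$. Let $G_L$ be the pointwise stabiliser of a mirror $L$. It has no invariants in $L^\perp$, so the sum of $f$ over $G_L\setminus\{1\}$ is $2|G_L|$. Thus $\sum_sf(s)=2(N+A)$, and \eqref{eq:sum} gives $\langle f*f,\one\rangle=2(N+A)^2/|G|$.

(iii) For a linear character $\lambda$, the bundle $P_\lambda$ has rank one, so $\ch_2(P_\lambda)=\frac12c_1(P_\lambda)^2$. By \eqref{eq:ch} this says that $\lambda_2-\one_2=\frac12(\lambda_1*\lambda_1-\nu)$. As $\lambda_1*\lambda_1=\lambda\nu$, we obtain $(\lambda(g)-1)(\nu(g)-2)=0$ for all elliptic $g$. Choose $\lambda$ with $\lambda(g)\ne1$.
\end{proof}

As a check, the ratio $6(N+2)^2/|G|$ is $27$ for $\Gamma\wr\mathfrak{S}_2$ and $Q_8\times_{\Z/2}D_8$, and $25$ for $\mathfrak{S}_3$ and $G_4$. For $G_4$, the function $\nu$ takes the values $0$, $8/3$ and $2$ on the elements of order $2$, $4$ and $6$. The last of these are exactly the elliptic elements outside the commutator subgroup.

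\section{Singular Calogero-Moser spaces}\label{sec:main}

\subsection{The main result}

\begin{prop}\label{prop:main}
Let $\dim V=4$ and let $G$ be irreducible. If some $X_{\bc}$ is smooth, then $G$ is $\Gamma\wr\mathfrak{S}_2$, $\mathfrak{S}_3$, $G_4$ or $Q_8\times_{\Z/2}D_8$.
\end{prop}

By Theorem \ref{thm:Nam}, $G$ is generated by reflections. Throughout the proof, (i), (ii) and (iii) refer to Corollary \ref{cor:num}.

Let $U=\{\eta\in\Lambda^2V^*:\eta\wedge\omega=0\}$. The wedge product makes $U$ a five-dimensional quadratic space, and $Sp(V)/\{\pm1\}=SO(U)$. The group $G$ preserves a definite real form of $U$. If $U$ is reducible then so is this real form, as its dimension is odd, and it then contains an invariant line or plane.

A non-isotropic line in $U$ corresponds to an unordered decomposition of $V$ into two orthogonal symplectic planes. A non-degenerate plane in $U$ contains exactly two isotropic lines, and these correspond to complementary Lagrangian planes in $V$. So there are three cases: $G$ permutes two orthogonal symplectic planes, $G$ permutes two complementary Lagrangian planes, or $U$ is irreducible.

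\subsection{Groups permuting two symplectic planes}\label{subsec:sympl}
Some reflection exchanges the two planes. We may therefore write $V=\C^2\oplus\C^2$ and $G=G^+\rtimes\langle\sigma\rangle$, where $\sigma$ is the flip and $G^+\subset SL_2\times SL_2$. Let $\Gamma$ be the image of $G^+$ under either projection, and let $\Gamma_0=\{x:(x,1)\in G^+\}$. The reflections in $G^+$ are $(x,1)$ and $(1,x)$ with $1\ne x\in\Gamma_0$. An element $(x,y)\sigma$ is a reflection if $xy=1$, and is elliptic otherwise.

By (iii), an elliptic element $(x,y)\sigma$ of $G$ is a product of two reflections. One factor lies in the normal subgroup $\Gamma_0\times\Gamma_0$, and the other has the form $(u,u^{-1})\sigma$. Hence $xy\in\Gamma_0$. It follows that
\[
G^+=\{(x,y)\in\Gamma\times\Gamma: xy\in\Gamma_0\},
\]
and, since this is a group, $\Gamma/\Gamma_0$ is abelian.

Put $p=|\Gamma/\Gamma_0|$ and $h=|\Gamma_0|$. Then $|G|=2ph^2$ and $N+2=(p+2)h$, so (i) gives $p\mid12$. If $h>1$ then $A=ph+2$ and $N+A=2(p+1)h$, so (ii) gives $p\mid4$. Thus for odd $p$ there are two possibilities. Either $p=1$ and $G=\Gamma\wr\mathfrak{S}_2$, or $(p,h)=(3,1)$ and $G=\mathfrak{S}_3$.

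Let $p$ be even. Take any homomorphism $\lambda:\Gamma/\Gamma_0\to\{\pm1\}$ and any $x\in\Gamma$ with $\lambda(x)=-1$. The map $(x',y')\sigma^i\mapsto\lambda(x')$ is a character of $G$, so (iii) applies to $g=(x,y)$ for every $y\in x^{-1}\Gamma_0$. Since $x\notin\Gamma_0$, a factorisation of $g$ into two reflections has the form
\[
g=(u,u^{-1})\sigma\cdot(w,w^{-1})\sigma,\qquad w=x^{-1}u,\quad y=u^{-1}x^{-1}u .
\]
Each such factorisation has $\kappa=(2-\tr x)/4$, by Lemma \ref{lem:kappa}. So every element of $x^{-1}\Gamma_0$ is conjugate to $x^{-1}$. As $\Gamma/\Gamma_0$ is abelian, this coset is the whole conjugacy class. We conclude that
\[
|C_\Gamma(x)|=p\qquad\text{and}\qquad p\,(2-\tr x)=8 .
\]
Since $\tr x$ is an algebraic integer and $p\mid12$, we have $p=2$ or $p=4$.

If $p=2$ then $x=-1$ and $|\Gamma|=2$, which makes $G$ reducible. Hence $p=4$ and $x$ has order four. Having an abelian quotient of order four, $\Gamma$ is cyclic or binary dihedral. If it is cyclic, then $|\Gamma|=|C_\Gamma(x)|=4$ and $G=G(4,4,2)\cong\Z/2\wr\mathfrak{S}_2$. Otherwise $\Gamma$ has order $4m$ with $m\ge2$, and $\Gamma_0=[\Gamma,\Gamma]=\mu_m$. For even $m$ the quotient $\Gamma/\Gamma_0$ is a Klein four-group, so $x$ can be taken to be a generator of $\mu_{2m}$. Then $m=2$ and $G=Q_8\times_{\Z/2}D_8$.

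It remains to exclude odd $m\ge3$, which we do by the method of \cite{BS2}. Let $S$ be the minimal resolution of $\C^2/\mu_m$. It is a toric surface whose $m$ torus fixed points form a chain. A generator of $\Gamma/\Gamma_0\cong\Z/4$ reverses this chain, so it fixes the middle point $q_0$ and moves an end point $q_1$. Its square $-1$ lies in the torus and fixes both points. Being a non-trivial symplectic involution, it acts by $-1$ on their tangent planes.

The stabiliser of $(q_0,q_1)\in S\times S$ in $G'=G/(\Gamma_0\times\Gamma_0)$ is therefore $\{\pm1\}$. So the projective crepant model $(S\times S)/G'$ of $V/G$ has a singular point of type $\C^4/\{\pm1\}$. This point is terminal and $\Q$-factorial, and hence survives in any terminalisation of $(S\times S)/G'$. This contradicts Theorem \ref{thm:Nam}.

\subsection{Groups permuting two Lagrangian planes}
Suppose that $G$ permutes the summands of $V=\h\oplus\h^*$ and is not covered by Section \ref{subsec:sympl}. Write $V=\C^2\otimes\C^2$, so that the stabiliser of $\{\h,\h^*\}$ in $Sp(V)$ consists of the elements $u\otimes x$ with $u\in O_2$ and $x\in SL_2$. The subgroup $GL(\h)$ is given by $\det u=1$. Put $W=G\cap GL(\h)$. For $g=u\otimes x$, let $\bar g$ be the image of $x$ in $PGL_2$.

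If $\det u=-1$ and $x$ has eigenvalues $\xi^{\pm1}$, then $g$ has eigenvalues $\pm\xi^{\pm1}$. Such an element is a reflection if $\bar g=1$, and is elliptic otherwise. Since $G$ is generated by reflections, $G$ and $W$ have the same image $\bar G$ in $PGL_2$.

The representation $U$ has a summand $\det(u)\otimes\mathrm{Ad}(x)$, and by assumption this has no invariant non-isotropic line. So $\bar G$ is neither cyclic nor dihedral. It is therefore $\mathfrak{A}_4$, $\mathfrak{S}_4$ or $\mathfrak{A}_5$, of order $n=12$, $24$ or $60$. Let $\mu_d$ be the group of scalars in $W$, and let $\zeta=\exp(2\pi i/d)$.

Suppose first that $G=W$. If $d>2$, then $\zeta$ is elliptic and does not lie in $[G,G]\subset SL(\h)$. Its factorisations are $\zeta=r\cdot(r^{-1}\zeta)$, where $r$ is a reflection with determinant $\zeta$ on $\h$, and each has $\kappa=1$. The number of such $r$ is zero or at least three, because every non-trivial conjugacy class of $\bar G$ has at least three elements. This contradicts (iii). So $d\le2$, and $G$ is $G_4$ or $G_{12}$ by \cite{ST}. The group $G_{12}$ has order $48$ and $N=12$, and so fails (i). This agrees with the result of \cite{Be}.

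Now suppose that $G\ne W$. We show that this is impossible. This case includes the 39 groups left open in \cite{BST1}.

The reflections outside $W$ form a coset $\mu_dt$. For a non-scalar $w\in W$, the element $g=wt$ is elliptic and lies outside $[G,G]$. Each reflection $r\in W$ with $\bar r=\bar w$ gives two factorisations,
\[
g=r\cdot(r^{-1}g)=(gr^{-1})\cdot r,
\]
and there are no others. Here $\delta(g)=\delta(r)$, and reflections outside $W$ have $\delta=2$, so each factorisation has $\kappa=1/2$. By (iii), $W$ contains two reflections lying over $\bar w$.

The whole group $GL(\h)$ has only two such reflections. In a suitable basis they are $\diag(1,\eta)$ and $\diag(\eta^{-1},1)$, where $\eta$ has the same order as $\bar w$. Their ratio is the scalar $\eta$. So the order of every element of $\bar G$ divides $d$, and $N=2(n-1)+d$.

As $|G|=2nd$, condition (i) says that $nd$ divides $3(2n+d)^2$. This forces the largest power of $2$ dividing $n$ to divide $d$. Consequently $12\mid d$, and the order of every element of $\bar G$ divides $d/2$. The group $W$ is generated by $\mu_d$ and its reflections, so $\det W=\mu_{d/2}$. The character $\det^{d/4}$ of $W$ thus takes values $\pm1$. Conjugation by $t$ inverts $\det$, so this character extends to $G$. It sends $\zeta$ to $-1$, and hence $\nu(\zeta)=2$ by (iii).

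On the other hand, $W$ has no reflection of order $d\ge12$. So the only factorisations of $\zeta$ are the $d$ factorisations into two elements of $\mu_dt$. By Lemma \ref{lem:kappa},
\[
\nu(\zeta)=d\sin^2(\pi/d)<\pi^2/12<2,
\]
which is a contradiction.

\subsection{The primitive groups}\label{subsec:prim}
Finally, suppose that $U$ is irreducible. This case contains the other six open groups, denoted $W(O_i)$ and $W(P_i)$ in \cite{Co}. Since $\dim U=5$, the order of $G$ is divisible by $5$.

A reflection $s$ with eigenvalues $1,1,\xi,\xi^{-1}$ on $V$ has eigenvalues $1,\xi,\xi,\xi^{-1},\xi^{-1}$ on $U$, so it does not act as a scalar. Its trace $1+2(\xi+\xi^{-1})$ is non-zero, because $-1/2$ is not an algebraic integer. Burnside's lemma says that if the size of a conjugacy class is prime to the dimension of an irreducible representation, then the elements of the class act as scalars or have trace zero. Hence every class of reflections has size divisible by $5$, and $5\mid N$. But then $5$ does not divide $6(N+2)^2$, contrary to (i). This proves Proposition \ref{prop:main}.

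\subsection{Proof of Theorem \ref{thm:intro}}
Let $V$ now have any dimension, and suppose that $X_{\bc}$ is smooth. Then $G$ is generated by reflections. Decompose $V$ as an orthogonal sum of irreducible symplectic summands. Each reflection acts non-trivially on just one summand, so $G$, $H_{0,\bc}$ and $X_{\bc}$ all decompose as products, and each factor of $X_{\bc}$ is smooth. Factors of dimension two are of type (1). Factors of dimension four are covered by Proposition \ref{prop:main}, and larger ones by Theorem \ref{thm:known}. The converse is the first statement of Theorem \ref{thm:known}. \qed

\section{Non-projective resolutions}\label{sec:proper}

In this section $V$ and $G$ are arbitrary. Put $X_0=V/G$ and let $\pi:Y\to X_0$ be a symplectic, hence crepant, resolution. We cover $Y$ by open subsets of terminalisations, glue their Poisson deformations, and deduce that $X_0$ has a Poisson smoothing.

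\begin{lem}\label{lem:cover}
Every affine open subset $O\subset Y$ is isomorphic over $X_0$ to an open subset of a terminalisation of $X_0$.
\end{lem}

\begin{proof}
Choose a smooth variety $Y'$, projective and birational over $X_0$, which contains $O$ as an open subset. The pullback of the volume form of $X_0$ has an effective exceptional divisor $E\sim K_{Y'}$, disjoint from $O$. Run a $K_{Y'}$-minimal model program over $X_0$, which terminates by \cite{BCHM}. Every contracted curve has negative intersection with the transform of $E$, and so lies in its support. Hence no step affects $O$. At the end the transform of $E$ is nef and exceptional, so it is zero by the negativity lemma.
\end{proof}

Fix a finite affine cover $Y=\bigcup O_i$ and terminalisations $Y_i\supset O_i$. Let $X_0^\circ\subset X_0$ be the union of the strata of codimension at most two. It has transverse Kleinian singularities, so its only terminalisation is the minimal resolution $Y^\circ$. Thus $Y^\circ$ is an open subset of every $Y_i$. Its complement has codimension at least two, because the crepant divisors over $V/G$ come from reflections \cite{IR}. The inclusions $O_i\subset Y_i$ glue to a proper, birational, \'etale map $\pi^{-1}(X_0^\circ)\to Y^\circ$, so $Y^\circ$ is also an open subset of $Y$.

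The variety $X_0$ has rational singularities, and the complement of $X_0^\circ$ has codimension at least four. Therefore $H^q(Y,\cO)=0$ for $q>0$, and $H^q(Y^\circ,\cO)=0$ for $q=1,2$. Also $H^2(Y_i^{\mathrm{reg}})=H^2(Y^\circ)$ for each $i$. We use two known results.

\begin{itemize}
\item (Namikawa \cite{Na1,Na2}; see also \cite[Section 2]{Lo}.) Each $Y_i$ has a $\C^*$-equivariant Poisson deformation over $H^2(Y_i^{\mathrm{reg}})$ whose period map is the identity. Its affinisation is a flat deformation of $X_0$, and the affinisation map is an isomorphism over a dense conical open subset of the base.
\item (Kaledin and Verbitsky \cite[Theorem 3.6]{KV}.) A formal symplectic deformation of a smooth symplectic variety with $H^1(\cO)=H^2(\cO)=0$ is determined up to isomorphism by its period.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
Choose $b\in H^2(Y^\circ)$ lying in each of the finitely many dense open subsets above. Let $\mathcal{Y}_i\to\Spec\C[t]$ be the pullback of Namikawa's family along $t\mapsto tb$, and put $R_i=\cO(\mathcal{Y}_i)$. This is a positively graded flat $\C[t]$-algebra with $R_i/tR_i=\cO(X_0)$. The map $\mathcal{Y}_i\to\Spec R_i$ is an isomorphism where $t\ne0$.

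The formal deformations of $Y^\circ$ induced by the $\mathcal{Y}_i$ all have period $tb$. We may therefore identify them with a single system of sheaves $\cO_n$, flat over $\C[t]/(t^n)$. Let $j:Y^\circ\to Y$ be the inclusion, and put
\[
\mathcal{F}_n=j_*\cO_n,\qquad \mathcal{F}=\varprojlim\mathcal{F}_n,\qquad \hat R=H^0(Y,\mathcal{F}).
\]
On $O_i$, the sheaf $\cO_{\mathcal{Y}_i}/(t^n)$ is an iterated extension of copies of $\cO_{O_i}$. Its sections extend uniquely across subsets of codimension two, so it coincides with $\mathcal{F}_n$ there. Thus $\mathcal{F}$ is a flat formal deformation of $\cO_Y$, and $H^q(Y,\mathcal{F})=0$ for $q>0$. By induction on $n$, the map $R_i/t^nR_i\to H^0(Y^\circ,\cO_n)$ is an isomorphism. Hence $\hat R$ is the $t$-adic completion of $R_i$, for every $i$.

Let $I_i\subset R_i$ be the $(\dim V)$-th Fitting ideal of $\Omega_{R_i/\C[t]}$. It is homogeneous, and its zero set is the non-smooth locus of $\Spec R_i\to\Spec\C[t]$. The ideal $I=I_i\hat R$ does not depend on $i$, since it is closed and its image modulo $t^n$ is the corresponding Fitting ideal for $\hat R/t^n\hat R$.

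The map $\mathcal{Y}_i\to\Spec\C[t]$ is smooth on a neighbourhood of $O_i$. On this neighbourhood the zero set of $I_i$ lies in $\{t=0\}$, because $\mathcal{Y}_i=\Spec R_i$ where $t\neq 0$. Consequently there is an integer $l$ such that $t^l$ lies in the ideal sheaf $I\mathcal{F}$ on all of $Y$.

Choose generators $f_1,\dots,f_r$ of $I$, and form the Koszul complex $K(f;\mathcal{F})$. Its cohomology sheaves are killed by $I\mathcal{F}$, and hence by $t^l$. So its hypercohomology is killed by a power of $t$. Since $\mathcal{F}$ has no higher cohomology, this hypercohomology is the cohomology of $K(f;\hat R)$, one group of which is $\hat R/I$. Thus a power of $t$ lies in $I$.

The graded module $R_1/I_1$ embeds in its completion $\hat R/I$, so the same power of $t$ lies in $I_1$. The fibres of $\Spec R_1$ over $t\ne0$ are therefore smooth, and $X_0$ has a smoothing by a Poisson deformation. By Theorem \ref{thm:Nam} it has a projective symplectic resolution.
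\end{proof}

Corollary \ref{cor:intro} now follows from Theorems \ref{thm:intro}, \ref{thm:proper} and \ref{thm:Nam}.

\begin{thebibliography}{99}

\bibitem{Be} G. Bellamy, On singular Calogero-Moser spaces, \emph{Bull. Lond. Math. Soc.} 41 (2009), 315--326.

\bibitem{BS1} G. Bellamy and T. Schedler, A new linear quotient of $\C^4$ admitting a symplectic resolution, \emph{Math. Z.} 273 (2013), 753--769.

\bibitem{BS2} G. Bellamy and T. Schedler, On the (non)existence of symplectic resolutions of linear quotients, \emph{Math. Res. Lett.} 23 (2016), 1537--1564.

\bibitem{BST1} G. Bellamy, J. Schmitt and U. Thiel, Towards the classification of symplectic linear quotient singularities admitting a symplectic resolution, \emph{Math. Z.} 300 (2022), 661--681.

\bibitem{BST2} G. Bellamy, J. Schmitt and U. Thiel, On parabolic subgroups of symplectic reflection groups, \emph{Glasg. Math. J.} 65 (2023), 401--413.

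\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010), 405--468.

\bibitem{Bl} J. Block, Cyclic homology of filtered algebras, \emph{K-Theory} 1 (1987), 515--518.

\bibitem{BNT} P. Bressler, R. Nest and B. Tsygan, Riemann-Roch theorems via deformation quantization I, II, \emph{Adv. Math.} 167 (2002), 1--25 and 26--73.

\bibitem{BG} K. A. Brown and I. Gordon, Poisson orders, symplectic reflection algebras and representation theory, \emph{J. Reine Angew. Math.} 559 (2003), 193--216.

\bibitem{Co} A. M. Cohen, Finite quaternionic reflection groups, \emph{J. Algebra} 64 (1980), 293--324.

\bibitem{EG} P. Etingof and V. Ginzburg, Symplectic reflection algebras, Calogero-Moser space, and deformed Harish-Chandra homomorphism, \emph{Invent. Math.} 147 (2002), 243--348.

\bibitem{GK} V. Ginzburg and D. Kaledin, Poisson deformations of symplectic quotient singularities, \emph{Adv. Math.} 186 (2004), 1--57.

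\bibitem{Go} I. Gordon, Baby Verma modules for rational Cherednik algebras, \emph{Bull. Lond. Math. Soc.} 35 (2003), 321--336.

\bibitem{IR} Y. Ito and M. Reid, The McKay correspondence for finite subgroups of $SL(3,\C)$, in \emph{Higher-dimensional complex varieties (Trento, 1994)}, de Gruyter, 1996, 221--240.

\bibitem{KV} D. Kaledin and M. Verbitsky, Period map for non-compact holomorphically symplectic manifolds, \emph{Geom. Funct. Anal.} 12 (2002), 1265--1295.

\bibitem{KS} D. Kaplan and T. Schedler, Nonprojective crepant resolutions of quiver varieties, arXiv:2505.08624.

\bibitem{Lo} I. Losev, Deformations of symplectic singularities and orbit method for semisimple Lie algebras, \emph{Selecta Math.} 28 (2022); arXiv:1605.00592.

\bibitem{Na1} Y. Namikawa, Poisson deformations of affine symplectic varieties, \emph{Duke Math. J.} 156 (2011), 51--85.

\bibitem{Na2} Y. Namikawa, Poisson deformations and birational geometry, \emph{J. Math. Sci. Univ. Tokyo} 22 (2015), 339--359.

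\bibitem{NT} R. Nest and B. Tsygan, Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems, \emph{Asian J. Math.} 5 (2001), 599--635.

\bibitem{Qu} D. Quillen, Higher algebraic K-theory I, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{ST} G. C. Shephard and J. A. Todd, Finite unitary reflection groups, \emph{Canad. J. Math.} 6 (1954), 274--304.

\bibitem{Ve} M. Verbitsky, Holomorphic symplectic geometry and orbifold singularities, \emph{Asian J. Math.} 4 (2000), 553--563.

\bibitem{Ya} R. Yamagishi, On smoothness of minimal models of quotient singularities by finite subgroups of $SL_n(\C)$, \emph{Glasg. Math. J.} 60 (2018), 603--634.

\end{thebibliography}
\end{document}
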